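\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bphi}{\bm\phi}
\newcommand{\bPhi}{\bm\Phi}
\newcommand{\bet}{\bm\eta}
\newcommand{\bQ}{\bm Q}
\newcommand{\bR}{\bm R}
\newcommand{\bh}{\bm h}
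\newcommand{\tc}{\tilde c}
\newcommand{\eps}{\varepsilon}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}

\begin{document}
\title[Asymptotic stability of moving Q-balls]{Asymptotic Stability of Moving Q-Balls\\ for the Cubic Klein--Gordon Equation on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Q-balls of the one-dimensional complex cubic Klein--Gordon equation are orbitally stable exactly when their frequency satisfies $1/\sqrt2<|\omega|<1$. We prove that they are asymptotically stable throughout this range, except possibly along a sequence of frequencies that tends to the stability threshold. The result holds at every velocity, for all small perturbations in $H^1\times L^2$, and under no symmetry or spectral assumption. Each of these Q-balls has an internal mode, whose first radiating harmonic can have arbitrarily high order. Following an idea of Chen, Li and Yang for kinks, we use conservation laws to build a corrected velocity of bounded variation, and we place it in the coefficients of a virial functional. A Fourier transform in time then controls the internal mode and the radiation together.

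We determine the spectrum of the linearized operator at all stable frequencies. We also verify the Fermi golden rule at every order, by analytic continuation to the stability threshold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Complex scalar field equation}
A complex field $\phi\colon\R\times\R\to\C$ with the action
\[
\iint_{\R^{1+1}}\Big(\frac12|\pt\phi|^2-\frac12|\px\phi|^2-\frac12|\phi|^2+\frac14|\phi|^4\Big)\,dx\,dt
\]
evolves according to the cubic Klein--Gordon equation
\begin{equation}\label{eq:KG}
\pt^2\phi-\px^2\phi+\phi-|\phi|^2\phi=0 .
\end{equation}
We set $\bphi=(\phi_1,\phi_2)=(\phi,\pt\phi)$, and $f\cdot g=\Re(f\bar g)$ for complex numbers $f,g$. The equation is locally well posed in $H^1\times L^2$. It conserves energy, momentum and charge:
\[
\cE=\int\Big(\frac{|\phi_2|^2+|\phi_1'|^2+|\phi_1|^2}2-\frac{|\phi_1|^4}4\Big),\qquad
\cP=-\int\phi_2\cdot\phi_1',\qquad \cC=\int\phi_2\cdot i\phi_1 .
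\]
For $|\omega|<1$ let
\[
\kappa=\sqrt{1-\omega^2},\qquad Q(x)=Q_\omega(x)=\sqrt2\,\kappa\sech(\kappa x).
\]
The standing wave $e^{i\omega t}Q(x)$ solves \eqref{eq:KG} and is called a Q-ball. For $|c|<1$ and $\gamma=\gamma(c)=(1-c^2)^{-1/2}$, a Lorentz boost produces the moving Q-ball $e^{i\omega t/\gamma}\bQ_{\omega,c}(x-ct)$, where
\[
\bQ_{\omega,c}(x)=e^{-i\omega\gamma cx}\big(Q(\gamma x),\ i\omega\gamma Q(\gamma x)-c\gamma Q'(\gamma x)\big).
\]
By complex conjugation we may assume $\omega\ge0$. Q-balls are orbitally stable for $\omega_*<\omega<1$, where $\omega_*=1/\sqrt2$, and unstable for $\omega\le\omega_*$.

Orbital stability leaves open whether a perturbed Q-ball settles down. Simulations of \eqref{eq:KG} show oscillations of very long duration \cite{BFS,CDRS}. We prove that, for small perturbations and outside a discrete set of frequencies, these oscillations die out, and that the frequency and the velocity converge.

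\subsection{Main result}
We first describe the linearized problem and the Fermi golden rule. Linearizing \eqref{eq:KG} at $\phi=e^{i\omega t}(Q+ae^{i\tau t}+\bar be^{-i\tau t})$ gives $\cL(\tau)W=0$ for $W=(a,b)$, where
\begin{equation}\label{eq:L}
\cL(\tau)=-\px^2+\begin{pmatrix}1-(\omega+\tau)^2&0\\0&1-(\omega-\tau)^2\end{pmatrix}-Q^2M,\qquad M=\begin{pmatrix}2&1\\1&2\end{pmatrix}.
\end{equation}
Exchanging $a$ and $b$ changes the sign of $\tau$. The continuous spectrum corresponds to $|\tau|\ge1-\omega$. We call $W$ \emph{non-radiating} if $W'\in L^2(\R)$. Eigenfunctions and threshold resonances both have this property.

\begin{proposition}\label{prop:spec}
For every $\omega\in(\omega_*,1)$ there is $\lambda=\lambda(\omega)\in(0,1-\omega)$ with the following properties.
\begin{enumerate}
\item For $\tau\ge0$, the equation $\cL(\tau)W=0$ has a nonzero non-radiating solution only if $\tau\in\{0,\lambda\}$.
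\item For $\tau=0$ these solutions are spanned by $(Q,-Q)$ and $(Q',Q')$. For $\tau=\lambda$ they are spanned by a real, even, exponentially decaying function $Y$, and $\langle\cL'(\lambda)Y,Y\rangle<0$.
\item With $\|Y\|_{L^2}=1$, both $\lambda$ and $Y$ are analytic in $\omega$. The ratio $r(\omega)=\lambda/(1-\omega)$ satisfies $r'>0$.
\end{enumerate}
\end{proposition}

Thus there is always exactly one internal mode. Let $n\ge2$ and suppose that $(n-1)\lambda<1-\omega$. The harmonics $W_j=(a_j,b_j)$ of the internal mode and their sources $G_j=(G_j^+,G_j^-)$ are defined recursively by $W_0=(Q,Q)$, $W_1=Y$ and
\begin{equation}\label{eq:harm}
\begin{gathered}
G_j=\sum_{\substack{j_1+j_2+j_3=j\\ 0\le j_1,j_2,j_3<j}}\big(a_{j_1}a_{j_2}b_{j_3},\ b_{j_1}b_{j_2}a_{j_3}\big)\quad(2\le j\le n),\\
W_j=\cL(j\lambda)^{-1}G_j\quad(2\le j\le n-1).
\end{gathered}
\end{equation}
The inverses exist on $L^2$ by Proposition~\ref{prop:spec}, and all these functions are real, even and exponentially decaying. When $(n-1)\lambda<1-\omega<n\lambda$, the Fermi golden rule says that the next harmonic has to radiate:
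\begin{equation}\label{eq:FGR}
\text{the equation }\ \cL(n\lambda)W=G_n\ \text{ has no non-radiating solution.}
\end{equation}

\begin{proposition}\label{prop:FGR}
The function $r$ maps $(\omega_*,1)$ onto $(0,1)$. Set $\omega_1=1$ and define $\omega_n$ by $r(\omega_n)=1/n$ for $n\ge2$. For each $n\ge2$, condition \eqref{eq:FGR} holds for all but finitely many $\omega\in(\omega_n,\omega_{n-1})$.
\end{proposition}

Let $\Sigma$ consist of the $\omega_n$, $n\ge2$, and of the frequencies at which \eqref{eq:FGR} fails. By Proposition~\ref{prop:FGR}, the points of $\Sigma$ form a decreasing sequence in $(\omega_*,1)$ with limit $\omega_*$.

\begin{theorem}\label{thm:main}
Let $\omega_0\in(\omega_*,1)\setminus\Sigma$ and $c_0\in(-1,1)$. There is $\delta_0>0$ with the following property. If
\[
\|\bphi(0)-\bQ_{\omega_0,c_0}\|_{H^1\times L^2}\le\delta_0,
\]
then the solution $\bphi$ of \eqref{eq:KG} is global, and there exist $\omega_\pm\in(\omega_*,1)$, $c_\pm\in(-1,1)$ and $\theta,y\in C^1(\R)$ such that, for every $K>0$,
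\[
\lim_{t\to\pm\infty}\big\|e^{-i\theta(t)}\bphi(t,\cdot+y(t))-\bQ_{\omega_\pm,c_\pm}\big\|_{(H^1\times L^2)(-K,K)}=0 .
\]
Moreover, $\dot y(t)\to c_\pm$ and $\dot\theta(t)\to\omega_\pm/\gamma(c_\pm)$ as $t\to\pm\infty$.
\end{theorem}

\begin{remark}
Every compact subinterval of $(\omega_*,1]$ contains only finitely many points of $\Sigma$. In particular, all sufficiently small Q-balls are asymptotically stable. We do not locate the points of $\Sigma$ explicitly, and we make no claim, positive or negative, at those frequencies. The convergence cannot hold on the whole line, since a small second Q-ball may travel away from the first one \cite{BGL}.
\end{remark}

\begin{remark}
The proof rests on the bound \eqref{eq:final}, which says that $|z|^{n}$ and the local energy norm of the radiation belong to $L^2_t$. Here $z$ is the amplitude of the internal mode. The modulation equations then only give $\dot c\in L^2_t$, whereas the virial functional of a moving wave needs a velocity whose derivative is in $L^1_t$. Chen, Li and Yang \cite{CLY} met this obstacle for kinks with $n=2$. They removed it by correcting the velocity with the conserved momentum and using the corrected velocity inside the virial functional. We take this idea from them. Lemma~\ref{lem:nf} gives a form of it that works for every $n$ and for a wave whose rest energy varies: the corrected velocity is the ratio of a corrected momentum and a corrected energy.
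\end{remark}

\subsection{Literature}
Q-balls go back to Rosen \cite{Ros} and Coleman \cite{Col}. Their orbital stability theory is due to Shatah \cite{Sh}, Shatah and Strauss \cite{SS}, and Grillakis, Shatah and Strauss \cite{GSS}. Moving Q-balls are treated by Stuart \cite{St} and by Bellazzini, Ghimenti and Le Coz \cite{BGL}. For instability at the critical frequency on the line, see Wu \cite{Wu}.

The relaxation of a perturbed Q-ball of \eqref{eq:KG} has been studied numerically. Bowcock, Foster and Sutcliffe \cite{BFS} interpreted the observed oscillations as a breather. Ciurla, Dorey, Roma\'nczukiewicz and Shnir \cite{CDRS} attributed them instead to one bound mode and one quasinormal mode. A formal small amplitude description of these modes is given in \cite{Ev}. Proposition~\ref{prop:spec} confirms the count of bound modes at all stable frequencies. It also shows that the quasinormal mode never becomes an embedded eigenvalue.

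The damping of internal modes by radiation was understood by Sigal \cite{Sig}, Buslaev and Perelman \cite{BP}, and Soffer and Weinstein \cite{SW}. Resonances of higher order are treated in \cite{GS,BC}. Bambusi \cite{Bam} proved an abstract asymptotic stability theorem for ground states of Hamiltonian equations with symmetry. It assumes Strichartz estimates, spectral conditions and a Fermi golden rule, and it is aimed at Schr\"odinger equations in three dimensions. An argument of that kind yields scattering of the remainder, which small Q-balls rule out for \eqref{eq:KG}. We know of no earlier asymptotic stability result for Q-balls of a translation invariant Klein--Gordon equation on the line.

On the line, the virial method of Kowalczyk, Martel and Mu\~noz \cite{KMM1,KMM2} proves local decay in the energy space. It was extended to moving kinks by these authors and Van Den Bosch \cite{KMMV}, and to kinks with internal modes under odd perturbations in \cite{KM,CM2}. For Schr\"odinger solitons with an internal mode, see Martel \cite{Mar} and Cuccagna and Maeda \cite{CM3}. The closest work to ours is \cite{CLY}. It treats moving kinks of real scalar fields with one internal mode, assuming a repulsivity condition and a Fermi golden rule at the second harmonic, and it verifies these for two perturbative families. For a Q-ball the phase and the frequency must be modulated too, the spectral problem is a coupled system depending quadratically on $\tau$, and all orders $n$ occur.

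Several of our tools come from these and related works. The virial and transfer estimates of Section~\ref{sec:virial} are adapted from \cite{KMM2,KMMV,CLY}. The approximate solution of Section~\ref{sec:mod} is a refined profile in the sense of Cuccagna and Maeda \cite{CM1,CM2}. We do not use Darboux transformations. As in \cite{CM3}, the second virial estimate is replaced by a stationary estimate, which we obtain by compactness and rigidity in the spirit of \cite{MM}. The exclusion of embedded eigenvalues by complex analysis follows an idea of Perelman \cite{Per} and of Krieger and Schlag \cite{KS}; see \cite{CGP} for a different method for Schr\"odinger equations. Analyticity in a parameter was used in \cite{CM4} for a Fermi golden rule of third order. Here the nonvanishing needed at every order is found at the stability threshold, where the $n$-th harmonic no longer radiates.

\subsection{Notation}
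We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the real inner product of $L^2(\R)$. For $\bh=(h_1,h_2)$ we set $|\bh|_1^2=|h_1|^2+|h_1'|^2+|h_2|^2$. The symplectic form is
\[
\Omega(\bm f,\bm g)=\int(f_1\cdot g_2-f_2\cdot g_1).
\]
Implicit constants may depend on $\omega_0$ and $c_0$, but not on the parameters $A,\delta,\eps,T$ below. We use the operators
\[
L_+=-\px^2+\kappa^2-3Q^2,\qquad L_-=-\px^2+\kappa^2-Q^2 .
\]
Both have essential spectrum $[\kappa^2,\infty)$. The eigenvalues of $L_+$ are $-3\kappa^2$ and $0$, with eigenfunctions $Q^2$ and $Q'$. The only eigenvalue of $L_-$ is $0$, with eigenfunction $Q$. The charge of the Q-ball is $q(\omega)=\omega\|Q\|^2=4\omega\kappa$. Since $L_+\partial_\omega Q=2\omega Q$, we have
\begin{equation}\label{eq:q}
q'(\omega)=\|Q\|^2+4\omega^2\langle L_+^{-1}Q,Q\rangle=\frac{4(1-2\omega^2)}\kappa ,
\end{equation}
where $L_+$ is inverted on even functions.

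\subsection{Organization of the paper}
Sections \ref{sec:mod}--\ref{sec:close} deduce Theorem~\ref{thm:main} from the two propositions. In Section~\ref{sec:mod} we construct approximate solutions and decompose the field. Section~\ref{sec:virial} contains the velocity normal form and the virial estimate. In Section~\ref{sec:internal} we control the internal mode and a local norm of the radiation, and in Section~\ref{sec:close} we conclude. Propositions~\ref{prop:spec} and~\ref{prop:FGR} are proved in Sections~\ref{sec:spec} and~\ref{sec:FGR}, which are independent of Sections \ref{sec:mod}--\ref{sec:close}.

\section{Modulation and orbital stability around the Q-ball}\label{sec:mod}

In Sections \ref{sec:mod}--\ref{sec:close} we fix $\omega_0$ and $c_0$ as in Theorem~\ref{thm:main}. We let $n\ge2$ be the integer with $\omega_n<\omega_0<\omega_{n-1}$, and we write $\gamma_0=\gamma(c_0)$ and $\lambda_0=\lambda(\omega_0)$.

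\subsection{Orbital stability}
Equation \eqref{eq:KG} reads $\pt\bphi=X(\bphi)$ with $X(\bphi)=(\phi_2,\phi_1''-\phi_1+|\phi_1|^2\phi_1)$, and
\begin{equation}\label{eq:ham}
d\cE(\bphi)=\Omega(X(\bphi),\cdot),\qquad d\cP(\bphi)=\Omega(-\px\bphi,\cdot),\qquad d\cC(\bphi)=\Omega(i\bphi,\cdot).
\end{equation}
At $\bQ_{\omega,c}$ we have $\cC=q(\omega)$, $\cE=\gamma E(\omega)$ and $\cP=c\gamma E(\omega)$, where $E(\omega)=\|Q'\|^2+\omega^2\|Q\|^2$. Since $q'(\omega_0)<0$,
\begin{equation}\label{eq:diffeo}
(\omega,c)\mapsto(\cC,\cP)(\bQ_{\omega,c})\quad\text{is a diffeomorphism near }(\omega_0,c_0).
\end{equation}

The Q-ball $\bQ=\bQ_{\omega,c}$ is a critical point of $S=\cE-c\cP-\omega\gamma^{-1}\cC$. Writing $g_1(x)=e^{-i\omega\gamma cx}(u+iv)(\gamma x)$ with $u,v$ real, and completing a square, we find
\[
d^2S(\bQ)[\bm g,\bm g]=\big\|g_2+cg_1'-i\omega\gamma^{-1}g_1\big\|^2+\gamma^{-1}\big(\langle L_+u,u\rangle+\langle L_-v,v\rangle\big).
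\]
This form has one negative direction, its kernel is spanned by $i\bQ$ and $\px\bQ$, and it is coercive on a complement of these three directions. Moreover, $d^2S[\partial_\omega\bQ,\cdot]=\gamma^{-1}d\cC$ and $d\cC\,\partial_\omega\bQ=q'<0$. Therefore
\begin{equation}\label{eq:coerc}
d^2S(\bQ)\ \text{ is coercive on }\ \ker d\cC(\bQ)\big/\operatorname{span}\{i\bQ,\px\bQ\}.
\end{equation}
This is the source of the following known result \cite{GSS,St,BGL}.

\begin{lemma}\label{lem:orb}
For every $\delta>0$ there is $\delta_0>0$ such that, if $\|\bphi(0)-\bQ_{\omega_0,c_0}\|_{H^1\times L^2}\le\delta_0$, then $\bphi$ is global and
\[
\sup_{t\in\R}\ \inf_{\theta,y\in\R}\|e^{-i\theta}\bphi(t,\cdot+y)-\bQ_{\omega_0,c_0}\|_{H^1\times L^2}\le\delta .
\]
\end{lemma}

\subsection{Approximate solutions carrying the internal mode}

\begin{lemma}\label{lem:profile}
For $\omega$ near $\omega_0$ there are polynomials in $z,\bar z$,
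\[
U(x,z)=\sum_{j+k\le n}z^j\bar z^kU_{jk}(x),\qquad \Lambda=\lambda+\sum_{1\le k<n/2}\lambda_k|z|^{2k},
\]
with real coefficients, $U_{00}=Q$ and $(U_{10},U_{01})=Y$, such that $\psi(t,x)=e^{i\omega t}U(x,ze^{i\Lambda t})$ satisfies
\[
\pt^2\psi-\px^2\psi+\psi-|\psi|^2\psi=-e^{i\omega t}R(x,ze^{i\Lambda t}).
\]
Here $R$ is a polynomial equal to $z^nG_n^++\bar z^nG_n^-$ plus terms of degree greater than $n$. The coefficients of $U$ and $R$ are even in $x$, smooth in $(x,\omega)$, and exponentially decaying with all their derivatives.
\end{lemma}

\begin{proof}
On $e^{i\omega t}z^j\bar z^ke^{i(j-k)\Lambda t}$ the operator $\pt^2$ acts as $-(\omega+(j-k)\Lambda)^2$. We cancel the coefficients of $z^j\bar z^k$ and $z^k\bar z^j$, for $j\ge k$, by induction on $j+k\ge2$. This requires
\[
\cL((j-k)\lambda)(U_{jk},U_{kj})+\mathbf 1_{j=k+1}\,\lambda_k\cL'(\lambda)Y=F_{jk},
\]
where $F_{jk}$ is real, even, exponentially decaying and known from earlier steps.

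If $j=k$, the two equations coincide and involve only $L_+U_{jj}$, and $L_+$ is invertible on even functions. If $j=k+1$, we use $\langle\cL'(\lambda)Y,Y\rangle\ne0$ to choose $\lambda_k$ so that the equation is solvable, and we take the solution orthogonal to $Y$. If $2\le j-k\le n-1$, the operator is invertible. In all these cases $(j-k)\lambda<1-\omega$, so the solution and its derivatives decay exponentially.

For $k=0$ the recursion is \eqref{eq:harm}. The only remaining case is $(j,k)=(n,0)$, where $F_{n0}=G_n$. There we set $U_{n0}=U_{0n}=0$.
\end{proof}

We now apply the symmetries. For $p=(\theta,y,\omega,c,z)\in\R^4\times\C=\R^6$ define
\[
\Psi_p(t,x)=e^{i\theta}\psi\big(\gamma(t-c(x-y)),\gamma(x-y-ct)\big),\qquad \bPhi_p=(\Psi_p,\pt\Psi_p)|_{t=0}.
\]
For $z=0$ this is $e^{i\theta}\bQ_{\omega,c}(\cdot-y)$. A time translation of $\Psi_p$ moves $p$ along the vector field
\[
V(p)=(\omega/\gamma,\ c,\ 0,\ 0,\ i\Lambda z/\gamma).
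\]
By Lorentz invariance, and with $\xi=x-y$,
\begin{equation}\label{eq:profile}
X(\bPhi_p)=d\bPhi_p\,V(p)+\bR_p,\qquad
\bR_p=\big(0,\ e^{i\theta-i\omega\gamma c\xi}R(\gamma\xi,ze^{-i\Lambda\gamma c\xi})\big).
\end{equation}
Here $d\bPhi_p$ is the differential in $p$. We fix $\beta\in(0,1)$ so small that, with
\[
\rho(\xi)=\sech(\beta\xi),
\]
the function $\bPhi_p$ and its derivatives in $(x,p)$ up to order four are $O(\rho^4)$, and
\[
|\bR_p|\lesssim|z|^n\rho^4,\qquad |\partial_p\bR_p|\lesssim|z|^{n-1}\rho^4 .
\]

Let $p_0=(0,0,\omega_0,c_0,0)$, let $\cT$ be the range of $d\bPhi_{p_0}$, and let
\[
\cH=dX(\bQ_{\omega_0,c_0})+c_0\px-i\omega_0/\gamma_0 .
\]
By \eqref{eq:ham}, $\Omega(\cH\bm f,\bm g)=d^2S[\bm f,\bm g]$. Hence $\cH$ is skew with respect to $\Omega$.

\begin{lemma}\label{lem:T}
The space $\cT$ has dimension six and is invariant under $\cH$. The eigenvalues of $\cH|_\cT$ are $0$ and $\pm i\lambda_0/\gamma_0$. The form $\Omega$ is nondegenerate on $\cT$.
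\end{lemma}

\begin{proof}
Differentiating \eqref{eq:profile} at $p_0$ gives $\cH\,d\bPhi_{p_0}=d\bPhi_{p_0}\,dV(p_0)$. Let $\cT_0$ be spanned by the derivatives in $\theta,y,\omega,c$, and let $\cT_1$ be spanned by those in $z$. Then $\cH^2=0$ on $\cT_0$ and $\cH^2=-\lambda_0^2/\gamma_0^2$ on $\cT_1$. So these two spaces are $\Omega$-orthogonal.

By \eqref{eq:ham}, the derivatives in $\theta$ and $y$ pair to zero with each other. Their pairings with the derivatives in $\omega$ and $c$ form the Jacobian matrix of \eqref{eq:diffeo}. Hence $\cT_0$ has dimension four and $\Omega$ is nondegenerate on it.

The space $\cT_1$ consists of the Cauchy data of the boosted linear oscillations associated with $Y\neq0$, so it has dimension two. If $0\ne\bm g\in\cT_1$, then $d\cC\,\bm g=\Omega(i\bQ,\bm g)=0$ and $\bm g\notin\cT_0$. By \eqref{eq:coerc}, $\Omega(\cH\bm g,\bm g)>0$.
\end{proof}

\subsection{Modulation and decomposition}
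By Lemmas \ref{lem:orb} and \ref{lem:T} and the implicit function theorem, there is $p\in C^1(\R;\R^6)$ such that
\begin{equation}\label{eq:decomp}
\bphi(t)=\bPhi_{p(t)}+\bet(t),\qquad \Omega(\bet,\partial_{p_j}\bPhi_p)=0\quad(1\le j\le6),
\end{equation}
and, for all $t$,
\begin{equation}\label{eq:small}
|\omega-\omega_0|+|c-c_0|+|z|+\|\bet\|_{H^1\times L^2}\le\delta .
\end{equation}
The number $\delta$ can be made as small as we wish by decreasing $\delta_0$. From now on we drop the index $p$, and all weights are evaluated at $\xi=x-y(t)$. We use the two local quantities
\[
N_0^2=|z|^{2n}+\|\rho\eta_1\|^2,\qquad N_1^2=|z|^{2n}+\int\rho^2|\bet|_1^2 .
\]
With $m=\dot p-V(p)$, the radiation solves
\begin{equation}\label{eq:eta}
\pt\bet=dX(\bPhi)\bet+\bm B+\bR-d\bPhi\,m,\qquad \bm B=X(\bPhi+\bet)-X(\bPhi)-dX(\bPhi)\bet .
\end{equation}
The first component of $\bm B$ vanishes, and $|\bm B|\lesssim|\eta_1|^2$.

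\begin{lemma}\label{lem:mod}
We have $|m|\lesssim N_0$. Moreover,
\begin{equation}\label{eq:system}
\pt\eta_1=\eta_2+f_1,\qquad \pt\eta_2=\eta_1''-\eta_1+|\eta_1|^2\eta_1+f_2,
\end{equation}
where $\|\rho^{-2}f_1\|+\|\rho^{-2}f_1'\|+\|\rho^{-2}f_2\|\lesssim N_0$.
\end{lemma}

\begin{proof}
Write $\partial_j=\partial_{p_j}$. By \eqref{eq:profile},
\[
dX(\bPhi)\partial_j\bPhi=d(\partial_j\bPhi)V+d\bPhi\,\partial_jV+\partial_j\bR .
\]
We differentiate the orthogonality conditions in time and use this identity together with the skewness of $dX(\bPhi)$. The result is
\[
\Omega(d\bPhi\,m,\partial_j\bPhi)-\Omega(\bet,d(\partial_j\bPhi)m)=\Omega(\bm B+\bR,\partial_j\bPhi)-\Omega(\bet,\partial_j\bR).
\]
The left side is a uniformly invertible linear function of $m$, by Lemma~\ref{lem:T}. The last term involves only $\eta_1$, so the right side is $O(N_0)$.

Finally, $f_1=-(d\bPhi\,m)_1$. The function $f_2$ is the sum of $(\bR-d\bPhi\,m)_2$ and of cubic terms that contain both $\Phi_1$ and $\eta_1$. The latter are $O(\rho^4|\eta_1|)$.
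\end{proof}

\section{Estimate of the radiation component at large scale}\label{sec:virial}

For $A\ge2$ let $\zeta=\zeta_A=\rho^{1/A}$. For $T>0$ let $\mathsf N=\int_0^TN_0^2\,dt$. This section proves the following estimate.

\begin{proposition}\label{prop:virial}
If $A\ge2$ and $A\delta$ is sufficiently small, then
\[
\int_0^T\!\!\int\zeta_A^4\Big(|\eta_1'+c_0\eta_2|^2+A^{-2}|\bet|_1^2\Big)\,dx\,dt\lesssim A\delta^2+\mathsf N .
\]
\end{proposition}

\subsection{Normal forms from the conservation laws}
For $F\in\{\cE,\cP,\cC\}$ we define the corrected quantity $\tilde F$, and then the corrected velocity $\tc$, by
\[
\tilde F(t)=F(\bPhi)+dF(\bPhi)\bet,\qquad \tc=\tilde\cP/\tilde\cE .
\]

\begin{lemma}\label{lem:nf}
We have
\[
|\tilde F-F(\bPhi)|\lesssim N_0^2,\qquad \Big|\frac{d\tilde F}{dt}\Big|+\Big|\frac{d\tc}{dt}\Big|\lesssim N_1^2,\qquad |\tc-c|+|\tc-\dot y|\lesssim N_0 .
\]
\end{lemma}

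\begin{proof}
By \eqref{eq:ham}, \eqref{eq:profile} and \eqref{eq:decomp}, we have $d\cP(\bPhi)\bet=d\cC(\bPhi)\bet=0$ and $d\cE(\bPhi)\bet=\Omega(\bR,\bet)$. This gives the first bound.

Conservation of $F$ means that $dF(\bphi)X(\bphi)=0$ identically. Differentiating this identity at $\bPhi$ in the direction $\bet$ gives $dF(\bPhi)\,dX(\bPhi)\bet=-d^2F(\bPhi)[X(\bPhi),\bet]$. Therefore
\begin{align*}
\frac{d\tilde F}{dt}&=dF(\bPhi)X(\bPhi+\bet)+d^2F(\bPhi)[\pt\bPhi,\bet]\\
&=dF(\bPhi)\bm B+d^2F(\bPhi)[d\bPhi\,m-\bR,\bet]=O(N_0N_1).
\end{align*}
Since $\tilde\cE$ is close to $\gamma_0E(\omega_0)>0$, the bound for $d\tc/dt$ follows.

For the last bound it suffices, by Lemma~\ref{lem:mod}, to show that
\begin{equation}\label{eq:PcE}
\cP(\bPhi)-c\,\cE(\bPhi)=O(|z|^n).
\end{equation}
We may take $\theta=y=0$. Let $\mathcal K(\bphi)$ be the integral of $x$ times the energy density. For smooth decaying $\bphi$ we have $d\mathcal K(\bphi)X(\bphi)=\cP(\bphi)$. Also $\partial_y\mathcal K(\bPhi)=\cE(\bPhi)$ and $\partial_\theta\mathcal K(\bPhi)=0$. Let $\vartheta=\arg z$. Applying $d\cE$, $d\cP$ and $d\mathcal K$ to \eqref{eq:profile}, we obtain
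\[
|\partial_\vartheta\cE(\bPhi)|+|\partial_\vartheta\cP(\bPhi)|\lesssim|z|^n,\qquad
\cP(\bPhi)-c\,\cE(\bPhi)=\frac\Lambda\gamma\,\partial_\vartheta\mathcal K(\bPhi)+O(|z|^n).
\]
The second relation shows that the mean of $\cP(\bPhi)-c\,\cE(\bPhi)$ over $\vartheta$ is $O(|z|^n)$. The first shows that its oscillation is $O(|z|^n)$. This proves \eqref{eq:PcE}.
\end{proof}

\subsection{Transfer estimates}
We set
\[
\ell=1-\tc^{\,2},\qquad D=\eta_1'+\tc\,\eta_2,\qquad w=\zeta D+\ell\zeta'\eta_1,\qquad
\mathsf B=\delta^2+\mathsf N+\int_0^T\|w\|^2dt .
\]
By Lemma~\ref{lem:nf}, $|\tc-c_0|\lesssim\delta$, so $\ell$ is bounded below. We also have
\[
\frac{\zeta'}\zeta=-\frac\beta A\tanh(\beta\xi),\qquad \zeta\zeta''-(\zeta')^2=-\frac{\beta^2}A\rho^2\zeta^2 .
\]
Let $h(\xi)$ be smooth with bounded derivatives, and let $k\in\{2,4\}$. Then \eqref{eq:system} and an integration by parts give
\begin{gather}
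\tc\,\frac d{dt}\int h|\eta_1|^k=(1-\tc\dot y)\int h'|\eta_1|^k+k\int h|\eta_1|^{k-2}\eta_1\cdot(D+\tc f_1),\label{eq:id1}\\
\frac d{dt}\int h\,\eta_1\cdot\eta_2=\int h\,\mathfrak g-\int h'\eta_1\cdot(\eta_1'+\dot y\eta_2)+\int h\,(f_1\cdot\eta_2+f_2\cdot\eta_1),\label{eq:id2}
\end{gather}
where $\mathfrak g=|\eta_2|^2-|\eta_1'|^2-|\eta_1|^2+|\eta_1|^4$. These identities, and the local conservation laws below, hold in the energy space by mollification in $x$.

\begin{lemma}\label{lem:transfer}
If $A\delta$ is sufficiently small, then
\[
\int_0^T\!\!\int\zeta^2|\eta_1|^4\lesssim A^2\delta^2\,\mathsf B,\qquad
\int_0^T\!\!\int\zeta^4|\bet|_1^2\lesssim A^2\,\mathsf B,\qquad \int_0^TN_1^2\lesssim\mathsf B .
\]
\end{lemma}

\begin{proof}
Let $(k,j)=(4,2)$ or $(2,4)$, and put $I=\int_0^T\!\int\zeta^j|\eta_1|^k$. We use \eqref{eq:id1} with $h=\pm\zeta^j\tanh(\beta\xi)$, where the sign is that of $k-j$. We substitute $D=(w-\ell\zeta'\eta_1)/\zeta$ and $1-\tc\dot y=\ell+O(\delta)$. The coefficient of $|\eta_1|^k$ becomes
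\[
\ell\Big(h'-kh\frac{\zeta'}\zeta\Big)+O(\delta\zeta^j)
=\ell\zeta^j\Big(\frac{2\beta}A\tanh^2(\beta\xi)\pm\beta\rho^2\Big)+O(\delta\zeta^j)\ \ge\ \frac{\ell\beta}A\zeta^j-2\rho^2 .
\]
We integrate in time. On the left of \eqref{eq:id1} we integrate by parts and use $|d\tc/dt|\lesssim\delta^2$, which gives $O(\delta^k+\delta^2I)$. Since $\|\eta_1\|_{L^\infty}\lesssim\delta$, we obtain
\[
\frac IA\lesssim\delta^{k-2}(\delta^2+\mathsf N)+\int_0^T\!\!\int\zeta^{j-1}|\eta_1|^{k-1}|w|
\lesssim\delta^{k-2}\mathsf B+\big(\delta^{k-2}I\,\mathsf B\big)^{1/2}.
\]
Hence $I\lesssim A^2\delta^{k-2}\mathsf B$. For $k=4$ this is the first bound.

Next we use \eqref{eq:id2} with $h=\zeta^4$ or $h=\rho^2$. In both cases $|h'|\lesssim h\le\zeta^4$, and so $h|D|^2\lesssim|w|^2+h|\eta_1|^2$. Moreover,
\[
|\eta_2|^2-|\eta_1'|^2=\ell|\eta_2|^2+2\tc\,\eta_2\cdot D-|D|^2 .
\]
Young's inequality and integration in time give $\int_0^T\!\int h|\bet|_1^2\lesssim\mathsf B+\int_0^T\!\int h|\eta_1|^2$. The last integral is at most $\mathsf N$ when $h=\rho^2$. When $h=\zeta^4$ it is $O(A^2\mathsf B)$, by the case $k=2$ above.
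\end{proof}

\subsection{Modified virial estimate}

\begin{proof}[Proof of Proposition~\ref{prop:virial}]
The energy density, momentum density and stress of the radiation are
\[
\mathfrak e=\frac{|\bet|_1^2}2-\frac{|\eta_1|^4}4,\qquad \mathfrak p=-\eta_2\cdot\eta_1',\qquad
\mathfrak t=\frac{|\eta_2|^2+|\eta_1'|^2-|\eta_1|^2}2+\frac{|\eta_1|^4}4 .
\]
By \eqref{eq:system},
\begin{equation}\label{eq:laws}
\begin{aligned}
\pt\mathfrak e+\px\mathfrak p&=\eta_2\cdot f_2+\eta_1'\cdot f_1'+(1-|\eta_1|^2)\eta_1\cdot f_1,\\
\pt\mathfrak p+\px\mathfrak t&=-\eta_1'\cdot f_2-\eta_2\cdot f_1' .
\end{aligned}
\end{equation}
A direct computation gives
\begin{equation}\label{eq:boost}
\mathfrak t-2\tc\,\mathfrak p+\tc^{\,2}\mathfrak e=|D|^2+\frac\ell2\,\mathfrak g-\frac\ell4|\eta_1|^4 .
\end{equation}
Let $\varphi(\xi)=\int_0^\xi\zeta^2$, so that $|\varphi|\lesssim\min(|\xi|,A)$. We define
\[
\mathcal I=\int\varphi\,(\mathfrak p-\tc\,\mathfrak e)-\frac\ell2\int\zeta^2\eta_1\cdot\eta_2+\frac{\ell\tc}2\int\zeta\zeta'|\eta_1|^2,\qquad |\mathcal I|\lesssim A\delta^2 .
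\]
We first leave aside all terms that contain $f_1$, $f_2$, $d\tc/dt$ or $\dot y-\tc$. By \eqref{eq:laws}, \eqref{eq:boost}, \eqref{eq:id2} and \eqref{eq:id1}, the three parts of $\mathcal I$ then have the derivatives
\begin{gather*}
\int\zeta^2\Big(|D|^2+\frac\ell2\mathfrak g-\frac\ell4|\eta_1|^4\Big),\qquad
-\frac\ell2\int\zeta^2\mathfrak g+\ell\int\zeta\zeta'\eta_1\cdot D,\\
\frac{\ell^2}2\int(\zeta\zeta')'|\eta_1|^2+\ell\int\zeta\zeta'\eta_1\cdot D .
\end{gather*}
Adding them, we find
\[
\frac{d\mathcal I}{dt}=\|w\|^2-\frac{\ell^2\beta^2}{2A}\int\rho^2\zeta^2|\eta_1|^2-\frac\ell4\int\zeta^2|\eta_1|^4+\mathrm{Err},
\]
where $\mathrm{Err}$ collects the terms left aside.

The terms containing $f_1$ or $f_2$ are $O(N_0N_1)$, by Lemma~\ref{lem:mod} and $|\varphi|\le|\xi|$. The terms containing $d\tc/dt$ are $O(A\delta^2N_1^2)$, by Lemma~\ref{lem:nf}. This is the step that requires the corrected velocity. In the terms containing $\dot y-\tc$ the weights are differentiated, so these terms are bounded by a multiple of
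\[
N_0\int\zeta^2|\bet|_1^2\lesssim\delta N_0\Big(\int\zeta^4|\bet|_1^2\Big)^{1/2}.
\]
We integrate in time and apply Lemma~\ref{lem:transfer}. This yields
\[
\mathsf B\lesssim A\delta^2+\mathsf N+(\mathsf N\mathsf B)^{1/2}+(A\delta+A^2\delta^2)\mathsf B .
\]
Hence $\mathsf B\lesssim A\delta^2+\mathsf N$. Since $|\tc-c_0|\lesssim\delta\le1/A$, we also have
\[
\zeta^4|\eta_1'+c_0\eta_2|^2\lesssim|w|^2+A^{-2}\zeta^4|\bet|_1^2 .
\]
The proposition now follows from Lemma~\ref{lem:transfer}.
\end{proof}

\section{Estimate of the internal mode component}\label{sec:internal}

The constant in Proposition~\ref{prop:virial} does not depend on $A$. We now combine this fact with Proposition~\ref{prop:spec} and \eqref{eq:FGR} to bound $\mathsf N$.

\begin{proposition}\label{prop:internal}
If $\delta$ is sufficiently small, then $\int_0^TN_0^2\,dt\lesssim\delta^2$ for all $T>0$.
\end{proposition}

\subsection{The stationary problem}
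The operator $\cH$ is only real linear, so we complexify. A function $h$ is identified with the column $(h,\bar h)$, and we then allow arbitrary columns in $\C^2$. We keep the notation $\cH$, $\cT$ and $\Omega$ for the complex linear or bilinear extensions. In this subsection $(\omega,c,\gamma,\lambda)=(\omega_0,c_0,\gamma_0,\lambda_0)$. Explicitly,
\[
\cH\bh=\big(h_2+Kh_1,\ h_1''-h_1+Ph_1+Kh_2\big),
\]
where
\[
K=c\px-\frac{i\omega}\gamma\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
P=Q(\gamma x)^2\begin{pmatrix}2&e^{-2i\omega\gamma cx}\\e^{2i\omega\gamma cx}&2\end{pmatrix}.
\]
For $\tau\in\R$, the passage to the rest frame is
\[
(\mathcal S_\tau h)(x)=\diag\big(e^{ic(\gamma\tau+\omega)x},e^{ic(\gamma\tau-\omega)x}\big)\,h(x/\gamma).
\]
A direct computation shows that
\begin{equation}\label{eq:rest}
(i\tau-\cH)\bh=(0,f)\iff h_2=(i\tau-K)h_1\ \text{ and }\ \cL(\gamma\tau)\mathcal S_\tau h_1=\mathcal S_\tau f .
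\end{equation}
In that case $(\mathcal S_\tau h_1)'=\gamma\mathcal S_\tau(h_1'+ch_2)$. So $\mathcal S_\tau h_1$ is non-radiating exactly when $h_1'+ch_2\in L^2$.

Put $\tau_0=n\lambda/\gamma$. By \eqref{eq:profile}, for $p=(0,0,\omega,c,z)$ we have $\bR_p=z^n\bR_++\bar z^n\bR_-+O(|z|^{n+1})$, where
\[
\bR_\pm=\big(0,\ \mathcal S_{\pm\tau_0}^{-1}(G_n^\pm,G_n^\mp)\big).
\]

\begin{lemma}\label{lem:rigid}
Let $\tau\in\R$, $Z=(Z_+,Z_-)\in\C^2$ and $\bm m\in\cT$. Let $\bh$ satisfy $\int\rho|\bh|_1^2<\infty$ and $h_1'+ch_2\in L^2$. Suppose that
\[
(i\tau-\cH)\bh=Z_+\bR_++Z_-\bR_-+\bm m,\qquad(\tau\mp\tau_0)Z_\pm=0,\qquad\Omega(\bh,\cT)=0 .
\]
Then $Z=0$ and $\bh=0$.
\end{lemma}

\begin{proof}
Suppose that $Z_+\ne0$. Then $\tau=\tau_0$ and $Z_-=0$. By Lemma~\ref{lem:T}, $i\tau_0-\cH$ is invertible on $\cT$. After subtracting an element of $\cT$ from $\bh$, we obtain from \eqref{eq:rest} a non-radiating solution of $\cL(n\lambda)W=Z_+G_n$. This contradicts \eqref{eq:FGR}. The case $Z_-\ne0$ is the same after exchanging the two components. Thus $Z=0$.

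For $\bm g\in\cT$ we now have $\Omega(\bm m,\bm g)=i\tau\,\Omega(\bh,\bm g)+\Omega(\bh,\cH\bm g)=0$. Hence $\bm m=0$. By \eqref{eq:rest} and Proposition~\ref{prop:spec}, the solutions of $(i\tau-\cH)\bh=0$ with $h_1'+ch_2\in L^2$ form a space of dimension two if $\tau=0$, of dimension one if $\gamma\tau=\pm\lambda$, and of dimension zero otherwise. The eigenvectors of $\cH$ in $\cT$ exhaust these spaces. So $\bh\in\cT$, and $\Omega(\bh,\cT)=0$ forces $\bh=0$.
\end{proof}

Let $\bm e_j=\partial_{p_j}\bPhi_{p_0}$, and let $\mathcal Y_A$ be the Hilbert space $L^2(-A,A)\times H^{-1}(-A,A)$.

\begin{lemma}\label{lem:stat}
For every $\eps>0$ there is $A\ge2$ with the following property. For all $\tau\in\R$, $\bh\in H^1\times L^2$, $Z\in\C^2$ and $\bm m\in\cT$, set $\bm F=(i\tau-\cH)\bh-Z_+\bR_+-Z_-\bR_--\bm m$. Then
\begin{align*}
|Z|^2+\|\rho h_1\|^2\le{}&\eps\Big(\int_{-A}^A|h_1'+ch_2|^2+\int\rho|\bh|_1^2+\|\bm m\|^2\Big)\\
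&+A\Big(\|\bm F\|_{\mathcal Y_A}^2+\sum_\pm|(\tau\mp\tau_0)Z_\pm|^2+\sum_j|\Omega(\bh,\bm e_j)|^2\Big).
\end{align*}
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(\tau^k,\bh^k,Z^k,\bm m^k)$ with $A=k\to\infty$, normalized so that the left side equals $1$. The first bracket is then at most $1/\eps$, and the second tends to $0$. Along a subsequence, $Z^k\to Z$, $\bm m^k\to\bm m$, and $\bh^k\rightharpoonup\bh$ for the norm $(\int\rho|\bh|_1^2)^{1/2}$. By Rellich's theorem and $\rho^2/\rho\to0$ at infinity, $\rho h_1^k\to\rho h_1$ in $L^2$. Thus $|Z|^2+\|\rho h_1\|^2=1$. By lower semicontinuity, $h_1'+ch_2\in L^2(\R)$.

If $\tau^k$ has a bounded subsequence, the limit contradicts Lemma~\ref{lem:rigid}. If $|\tau^k|\to\infty$, then $Z=0$. In that case the first component of the definition of $\bm F$ shows that $\tau^kh_1^k$ is bounded in $L^2_{\rm loc}$. So $h_1=0$, which is again a contradiction.
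\end{proof}

\subsection{Fourier transform in time}

\begin{proof}[Proof of Proposition~\ref{prop:internal}]
Let $\eps>0$, let $A$ be given by Lemma~\ref{lem:stat}, and assume that $A\delta$ is small. Constants denoted by $C_A$ may depend on $A$. Put
\[
\bh(t,\xi)=e^{-i\theta(t)}\bet(t,\xi+y(t)),\qquad Z=(z^n,\bar z^n),\qquad \bm m=-d\bPhi_{p_0}\,m .
\]
By Lemma~\ref{lem:mod}, $\|\bm m\|\lesssim N_0$ and $|\dot y-c_0|+|\dot\theta-\omega_0/\gamma_0|\lesssim\delta$. Freezing the coefficients in \eqref{eq:eta} at $p_0$, we obtain
\[
\pt\bh=\cH\bh+Z_+\bR_++Z_-\bR_-+\bm m+\bm F,\qquad
\|\bm F\|_{\mathcal Y_A}^2\le C_A\delta^2\Big(N_0^2+\int_{-A}^A|\bh|_1^2\Big).
\]
Since $\dot z=i\Lambda z/\gamma+O(N_0)$ and $n\ge2$, we have $|\dot Z_\pm\mp i\tau_0Z_\pm|\lesssim\delta N_0$. By \eqref{eq:decomp}, $|\Omega(\bh,\bm e_j)|\lesssim\delta N_1$.

We may assume $T\ge2$. Let $\chi(t)\in[0,1]$ be a $1$-Lipschitz function that is supported in $[0,T]$ and equals $1$ on $[1,T-1]$. We apply Lemma~\ref{lem:stat}, at each $\tau$, to the Fourier transforms in time of $\chi\bh$, $\chi Z$ and $\chi\bm m$. We then integrate in $\tau$ and use Plancherel's theorem. By \eqref{eq:small}, the terms containing $\dot\chi$ contribute at most $C_A\delta^2$, and the two end intervals contribute $O(\delta^2)$ to $\mathsf N$.

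On $[-A,A]$ we have $\zeta_A^4\ge e^{-4}$. Also $\zeta_4^4=\rho$. So Proposition~\ref{prop:virial}, at the scales $A$ and $4$, bounds the time integral of the first bracket by $C(A\delta^2+\mathsf N)$, with $C$ independent of $A$ and $\eps$. It also bounds the time integral of the second bracket by $C_A\delta^2(1+\mathsf N)$. Therefore
\[
\mathsf N\le C\eps(A\delta^2+\mathsf N)+C_A\delta^2(1+\mathsf N).
\]
We fix $\eps$ with $C\eps\le\frac14$. This fixes $A$. We then take $\delta$ so small that $C_A\delta^2\le\frac14$, and the proposition follows.
\end{proof}

\section{Closing the final estimates}\label{sec:close}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We combine Proposition~\ref{prop:internal} with Proposition~\ref{prop:virial} for $A=2$, where $\zeta_2^4=\rho^2$. This gives
\begin{equation}\label{eq:final}
\int_0^\infty N_1^2\,dt=\int_0^\infty\Big(|z|^{2n}+\int\rho^2|\bet|_1^2\,dx\Big)dt\lesssim\delta^2 .
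\end{equation}
The function $|z|^{2n}+\int\rho^2\mathfrak e$ is comparable to $N_1^2$. By \eqref{eq:laws} and Lemma~\ref{lem:mod}, its time derivative is bounded. Since it is integrable, it tends to zero. Hence $N_1(t)\to0$ as $t\to\infty$.

By Lemma~\ref{lem:nf} and \eqref{eq:final}, the derivatives of $\tilde\cC$ and $\tilde\cP$ are integrable, so both quantities converge. They differ from $\cC(\bQ_{\omega,c})$ and $\cP(\bQ_{\omega,c})$ by $O(|z|+N_0^2)$, which tends to zero. By \eqref{eq:diffeo}, $(\omega(t),c(t))$ has a limit $(\omega_+,c_+)$. Since $m\to0$, we also obtain $\dot y\to c_+$ and $\dot\theta\to\omega_+/\gamma(c_+)$. Finally, by \eqref{eq:decomp},
\[
\big\|e^{-i\theta}\bphi(t,\cdot+y)-\bQ_{\omega_+,c_+}\big\|_{(H^1\times L^2)(-K,K)}\le C_K\big(N_1+|z|+|\omega-\omega_+|+|c-c_+|\big)\longrightarrow0 .
\]
All the estimates hold equally on $[-T,0]$, which gives the statement for $t\to-\infty$.
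\end{proof}

\section{Spectrum of the linearized operator}\label{sec:spec}

In this section we prove Proposition~\ref{prop:spec}. Let $s=\sech^2$, so that $s''=4s-6s^2$. Put
\[
\epsilon=\frac{1-\omega}{1+\omega},\qquad \tau=r(1-\omega).
\]
In the variable $\kappa x$, which we call $x$ again whenever $s$ appears, $\kappa^{-2}\cL(\tau)$ becomes
\begin{equation}\label{eq:M}
\begin{gathered}
\cM_{r,\epsilon}=-\px^2+\diag(k_1^2,k_2^2)-2sM,\\
k_1^2=(1-r)(1+r\epsilon),\qquad k_2^2=(1+r)(1-r\epsilon).
\end{gathered}
\end{equation}
We also use the variables $u=a+b$ and $v=a-b$. In these, $\cL(\tau)W=0$ reads
\begin{equation}\label{eq:uv}
(L_+-\tau^2)u=2\omega\tau v,\qquad(L_--\tau^2)v=2\omega\tau u .
\end{equation}
By Levinson's theorem \cite[Chapter~3]{CL}, the solutions behave at $\pm\infty$ like those of the system without potential. In particular, for $0\le\tau<1-\omega$ a non-radiating solution decays exponentially. The assertion for $\tau=0$ follows at once from \eqref{eq:uv}.

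\subsection{Counting eigenvalues and excluding threshold resonances}
Let
\[
\cN_\sigma=-\px^2+\diag(0,2\sigma)-2sM .
\]
Then $\cM_{r,\epsilon}=\cN_\sigma+k_1^2$ with $\sigma=2\omega\tau/\kappa^2$. For $0<\tau\le1-\omega$ we have $0<\sigma<1$.

\begin{lemma}\label{lem:count}
For $0<\sigma<1$, the operator $\cN_\sigma$ has exactly two negative eigenvalues on even functions and exactly one on odd functions. The equation $\cN_\sigma W=0$ has no nonzero non-radiating solution. For $\sigma=1$, the even non-radiating solutions are the multiples of $Y_0=(1-s,-s)$.
\end{lemma}

\begin{proof}
Consider the space of real pairs $(a,b)$ with $a'\in L^2$ and $b\in H^1$, with the norm $\|a'\|+\|a\sech\|+\|b\|_{H^1}$. Compactly supported smooth functions are dense in it. The quadratic form of $\cN_\sigma$ is continuous on this space and equals
\[
\frac12\int\big((u')^2+(v')^2-6su^2-2sv^2+\sigma(u-v)^2\big).
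\]
Fix a parity. Let $\iota(\sigma)$ be the Morse index of the form and $\nu(\sigma)$ its nullity. By density, $\iota(\sigma)$ is the number of negative eigenvalues. For $\sigma>0$, the null space consists of the non-radiating solutions of $\cN_\sigma W=0$.

A null vector with $b=0$ vanishes, by the second equation. Lowering $\sigma$ subtracts a positive multiple of $\|b\|^2$ from the form. Hence
\[
\iota(\sigma)+\nu(\sigma)\le\iota(\sigma')\qquad\text{for }0\le\sigma'<\sigma .
\]
At $\sigma=0$ the operator splits into $-\px^2-6s$ and $-\px^2-2s$. So $\iota(0)=2$ in the even case and $\iota(0)=1$ in the odd case.

At $\sigma=1$ the form is negative on $(u,v)=(s,0)$, and $\cN_1Y_0=0$. Thus $\iota(1)\ge1$ and $\nu(1)\ge1$ in the even case. The form is also negative on $(u,v)=(\sech',t\sech')$ for small $t>0$. Thus $\iota(1)\ge1$ in the odd case. All the assertions follow by comparing these bounds.
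\end{proof}

This proves part (1) of Proposition~\ref{prop:spec} at $\tau=1-\omega$.

\subsection{The internal mode}
Let $0<\tau\le1-\omega$. By Lemma~\ref{lem:count}, $\cL(\tau)$ has exactly two even eigenvalues and one odd eigenvalue below the edge $1-(\omega+\tau)^2\ge0$ of its essential spectrum. The test functions $(u,v)=(Q^2,0)$ and $(Q',0)$ show that the first even eigenvalue and the odd eigenvalue are negative. So only the second even eigenvalue $\mu(\tau)$ can vanish, and it is simple when it does.

We have $\mu(1-\omega)<0$. For small $\tau$, the eigenvalue $\mu(\tau)$ is the perturbation of the simple even eigenvalue $0$ of $\cL(0)$, whose eigenfunction is $(u,v)=(0,Q)$. Second order perturbation theory and \eqref{eq:q} give
\[
\mu(\tau)=-\frac{q'(\omega)}{\|Q\|^2}\tau^2+O(\tau^3)>0 .
\]
At any zero $\lambda$ of $\mu$, with eigenfunction $Y$, the second equation in \eqref{eq:uv} yields
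\[
\langle\cL'(\lambda)Y,Y\rangle=-\lambda(\|u\|^2+\|v\|^2)-2\omega\langle u,v\rangle=-\lambda\|u\|^2-\lambda^{-1}\langle L_-v,v\rangle<0 .
\]
Here $u\neq0$ by the first equation. Thus $\mu'<0$ at every zero, and $\mu$ has exactly one zero. Analytic perturbation theory and the implicit function theorem show that $\lambda$ and $Y$ are analytic in $\omega$.

We now prove that $r=\lambda/(1-\omega)$ has positive derivative. Let
\[
t=\frac{2\omega\lambda}{\kappa^2-\lambda^2}=\frac{2\omega r}{1+\omega-r^2(1-\omega)}\le r<1 .
\]
The even spectrum of $L_+$ lies at distance $\kappa^2-\lambda^2$ from $\lambda^2$. Also $(L_--\lambda^2)^{-1}\le(\kappa^2-\lambda^2)^{-1}$. Hence \eqref{eq:uv} gives $\|u\|\le t\|v\|$ and $\langle u,v\rangle\le t\|u\|^2$. It follows that $2\langle u,v\rangle<r(\|u\|^2+\|v\|^2)$. Up to a positive scaling factor, $\langle\partial_\epsilon\cM_{r,\epsilon}Y,Y\rangle$ is therefore equal to
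\[
(1-r)\|a\|^2-(1+r)\|b\|^2=\langle u,v\rangle-\frac r2(\|u\|^2+\|v\|^2)<0 .
\]
We have just seen that $\langle\partial_r\cM_{r,\epsilon}Y,Y\rangle<0$ as well. Differentiating $\cM_{r,\epsilon}Y=0$ and pairing with $Y$, we find $dr/d\epsilon<0$. Hence $r'(\omega)>0$.

\subsection{Absence of embedded eigenvalues}
For $\tau>1-\omega$ we have $k_1^2<0$. The next lemma therefore completes the proof of Proposition~\ref{prop:spec}.

\begin{lemma}\label{lem:emb}
If $k_1^2<0$ and $k_2^2\in\R$, the system $-W''+\diag(k_1^2,k_2^2)W=2sMW$ has no nonzero non-radiating solution.
\end{lemma}

\begin{proof}
If $k_2^2<0$, all nonzero solutions oscillate at infinity. So let $k_2=k\ge0$. The solutions with $W'\in L^2(0,\infty)$ are then the multiples of the Frobenius solution
\[
J(x)=(a,b)(x)=e^{-kx}\Big((0,1)+\sum_{j\ge1}J_je^{-2jx}\Big),
\]
and the series converges for $\Re x>0$. Suppose that $J'\in L^2(\R)$. By uniqueness, $J(-x)=\pm J(x)$.

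The function $J$ extends holomorphically to the plane slit along the two rays $\pm i[\pi/2,\infty)$. The series and the parity give
\[
J(x+i\pi)=e^{-i\pi k}J(x)\quad(\Re x>0),\qquad J(x+i\pi)=e^{i\pi k}J(x)\quad(\Re x<0).
\]
Consequently, continuation once around $i\pi/2$ multiplies $J$ by $e^{\pm2\pi ik}$.

On the other hand, $s=-(x-i\pi/2)^{-2}+O(1)$ near $i\pi/2$, and $2M$ has the eigenvalues $6$ and $2$. So $i\pi/2$ is a regular singular point with exponents $3,-2,2,-1$. All the eigenvalues of its monodromy equal $1$, and a single-valued solution has there a pole of order at most two. It follows that $k$ is an integer. Thus $J$ is meromorphic on $\C$, satisfies $J(x+i\pi)=(-1)^kJ(x)$, and has poles of order at most two, located at the zeros of $\cosh$.

The function $a\cosh^2$ is entire and periodic, and it is $O(e^{-k|\Re x|})$ as $|\Re x|\to\infty$. So $a=\alpha s$ for a constant $\alpha$, and $\alpha=0$ unless $k=0$. If $\alpha=0$, the first equation gives $b=0$, which is false. Hence $k=0$ and $\alpha\ne0$. The first equation now gives $b=\alpha(s+\frac12k_1^2-2)$. Inserting this in the second equation, $-b''=s(2a+4b)$, we find $k_1^2=2$. This contradicts $k_1^2<0$.
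\end{proof}

\section{Verifying the Fermi golden rule}\label{sec:FGR}

In this section we prove Proposition~\ref{prop:FGR}. Fix $n\ge2$ and let
\[
I_n=\{\omega\in(\omega_*,1):(n-1)\lambda<1-\omega\},\qquad \kappa_j=\Re\sqrt{1-(\omega+j\lambda)^2}.
\]
Since $r'>0$, the set $I_n$ is an interval. We extend the failure of \eqref{eq:FGR} to an analytic condition on all of $I_n$, including the part where $n\lambda$ lies below the continuous spectrum. We then study this condition at the two ends of $I_n$.

\subsection{An analytic reformulation}
For $\beta\in\R$ let $H^m_\beta$ be the space of even functions, scalar or vector valued, with $\cosh^\beta\!\cdot W\in H^m$. Let $k^2\in\R$, $\Re k\ge0$ and $\beta>0$. The operator $-\px^2+k^2\colon H^2_\beta\to H^0_\beta$ is an isomorphism if $\beta<\Re k$. If $\beta>\Re k$, it is injective, its range is the annihilator of $\cosh(kx)$, and its inverse on that range is
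\begin{equation}\label{eq:inv}
f\longmapsto\int_{|x|}^\infty\frac{\sinh(k(|x|-x'))}k\,f(x')\,dx' .
\end{equation}
For $\omega\in I_n$ we have $0\le\kappa_n<\kappa_{n-1}\le\kappa_1<\kappa$. For $j\le n$ we also have $1-(\omega-j\lambda)^2\ge\kappa^2$, because $n\lambda<2(1-\omega)<2\omega$. Define
\[
\Sigma_n=\{\omega\in I_n:\ G_n\in\cL(n\lambda)H^2_\beta\ \text{ for some }\beta>\kappa_n\}.
\]
Multiplying $Y$ by $t\ne0$ multiplies $W_j$ and $G_j$ by $t^j$. So $\Sigma_n$ does not depend on the normalization of $Y$.

\begin{lemma}\label{lem:analytic}
\begin{enumerate}
\item If $\omega\in I_n$, $n\lambda>1-\omega$ and \eqref{eq:FGR} fails, then $\omega\in\Sigma_n$.
\item If $\kappa_n<\beta<\kappa$ and $G_n\in H^0_\beta$, then $\omega\in\Sigma_n$ if and only if $G_n\in\cL(n\lambda)H^2_\beta$.
\item Locally in $I_n$, the set $\Sigma_n$ is the zero set of an analytic function.
\end{enumerate}
\end{lemma}

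\begin{proof}
(1) Let $W$ be the even part of a non-radiating solution. It grows at most like $|x|^{1/2}$, so $G_n+Q^2MW$ decays exponentially. On $x>0$, each component of $W$ is therefore the sum of an exponentially decaying function and a solution of the homogeneous equation with constant coefficients. The condition $W'\in L^2$ excludes the oscillating and the growing solutions. So $W\in H^2_\beta$ for some $\beta>0=\kappa_n$.

(2) If $W\in H^2_{\beta'}$ solves $\cL(n\lambda)W=G_n$ with $\kappa_n<\beta'<\beta$, then $G_n+Q^2MW\in H^0_\beta$. By \eqref{eq:inv} for the first component, and by invertibility for the second, $W\in H^2_\beta$.

(3) Locally we can fix $\beta\in(\kappa_n,\kappa_{n-1})$. Multiplication by $Q^2M$ is compact from $H^2_\beta$ to $H^0_\beta$. So $\cL(j\lambda)\colon H^2_\beta\to H^0_\beta$ is Fredholm, of index $0$ for $1\le j\le n-1$ and of index $-1$ for $j=n$. For $2\le j\le n$ it is injective, by Proposition~\ref{prop:spec}. The functions $Q$ and $Y$ are analytic in $\omega$ with values in $H^2_\beta$; for $Y$ this follows from $Y=(\cL(\lambda)+Q^2M)^{-1}Q^2MY$. Since $H^2_\beta$ is an algebra, the same holds for $W_2,\dots,W_{n-1}$ and $G_n$.

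Choose $f_0\in H^0_\beta$ outside the range of $\cL(n\lambda)$ at the given frequency. At nearby frequencies the map $(W,\Gamma)\mapsto\cL(n\lambda)W+\Gamma f_0$ is an isomorphism, and it depends analytically on $\omega$. So the equation
\begin{equation}\label{eq:border}
\cL(n\lambda)W+\Gamma f_0=G_n
\end{equation}
defines an analytic scalar function $\Gamma(\omega)$. By (2), its zero set is $\Sigma_n$.
\end{proof}

\subsection{The stability threshold}
Near $\omega_*$ the internal mode is essentially a slow oscillation of the phase. Conservation of charge then determines all its harmonics to leading order.

\begin{lemma}\label{lem:left}
We have $\lambda\to0$ as $\omega\downarrow\omega_*$. If $\omega>\omega_*$ is close enough to $\omega_*$, then $\omega\in I_n\setminus\Sigma_n$.
\end{lemma}

\begin{proof}
We compute with complex polynomials in $z$ modulo $z^{n+1}$. For a small real parameter $\tau$, a dot denotes the derivation $i\tau z\partial_z$. Functions of $x$ are taken in $H^2_{1/3}$. Note that $1/3<\kappa<1$ near $\omega_*$.

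\smallskip\noindent\emph{Step 1: Reduction to the frequency.}
Given $\nu=\sum_{j=1}^n\nu_jz^j$, put $\varpi=\omega+\nu$ and
\begin{align*}
E_1&=\ddot u-2\varpi\dot v-\dot\varpi v-\varpi^2u-u''+u-(u^2+v^2)u,\\
E_2&=\ddot v+2\varpi\dot u+\dot\varpi u-\varpi^2v-v''+v-(u^2+v^2)v .
\end{align*}
The equations $E_1=E_2=0$ express \eqref{eq:KG} for $\phi=e^{i\int\varpi}(u+iv)$. We look for $u=Q+\sum_{j\ge1}u_jz^j$ and $v=\sum_{j\ge1}v_jz^j$, with $\int v_jQ=0$, such that $E_1=0$ and $E_2=eQ$ for some scalar polynomial $e$.

At order $z^j$ this is a linear system for $(u_j,v_j)$. At $\tau=0$ its operator is $L_+$ on even functions together with $L_-$ on $Q^\perp$, and so it is invertible. Hence, for $(\omega,\tau)$ near $(\omega_*,0)$, there is a unique solution. The functions $u_j$ and $v_j$ are polynomials in $\nu_1,\dots,\nu_j$ without constant term, with coefficients analytic in $(\omega,\tau)$. For $\tau=0$ we have $v=0$, and $u$ is the Taylor polynomial of $Q_{\omega+\nu}$.

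The charge
\[
\mathsf q=\int\big(\varpi(u^2+v^2)+u\dot v-v\dot u\big)
\]
satisfies $\dot{\mathsf q}=\int(uE_2-vE_1)=e\int uQ$. The polynomial $\int uQ$ is invertible. So $E_2=0$ as soon as $\mathsf q$ is constant in $z$.

\smallskip\noindent\emph{Step 2: Expansion of the charge.}
For $\tau=0$ we have $\mathsf q=q(\omega+\nu)$. Hence, for $j\ge1$, the coefficient of $z^j$ in $\mathsf q$ is
\begin{equation}\label{eq:charge}
\Delta(\omega,j\tau)\nu_j+\sum_{l=1}^{j-1}\Big(\frac12q''(\omega)+O(\tau)\Big)\nu_l\nu_{j-l}+O\Big(\max_{l<j}|\nu_l|^3\Big),
\end{equation}
where the last two terms do not involve $\nu_j$, and they are absent for $j=1$. To compute $\Delta$, let $\Pi$ be the orthogonal projection onto $Q^\perp$. The linearized system for $\nu=z$ is
\[
(L_+-\tau^2)u_1-2i\omega\tau v_1=2\omega Q,\qquad(L_--\tau^2)v_1+2i\omega\tau\Pi u_1=0,
\]
and $\Delta(\omega,\tau)=\|Q\|^2+2\omega\int u_1Q$. Set $B_\tau=1+4\omega^2(L_--\tau^2)^{-1}\Pi\ge1$. Eliminating $v_1$ and using \eqref{eq:q}, we obtain
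\[
\Delta(\omega,\tau)=\|Q\|^2+4\omega^2\big\langle(L_+-\tau^2B_\tau)^{-1}Q,Q\big\rangle=q'(\omega)+\Delta_2(\omega)\tau^2+O(\tau^4),
\]
where $\Delta_2=4\omega^2\langle B_0L_+^{-1}Q,L_+^{-1}Q\rangle>0$.

\smallskip\noindent\emph{Step 3: The harmonics.}
We have $q'(\omega_*)=0$ and $q''(\omega_*)=-16$. So for $\omega>\omega_*$ near $\omega_*$ there is a root $\tau>0$ of $\Delta(\omega,\tau)=0$, and $\tau\to0$ as $\omega\downarrow\omega_*$. For this root,
\[
\Delta(\omega,j\tau)=\Delta_2(\omega)(j^2-1)\tau^2+O(\tau^4).
\]
We take $\nu_1=\tau^2$ and choose $\nu_2,\dots,\nu_n$ successively so that \eqref{eq:charge} vanishes. Then $\nu_j=\tau^2(\alpha_j+o(1))$, where
\[
\alpha_1=1,\qquad \Delta_2(\omega_*)(j^2-1)\alpha_j=8\sum_{l=1}^{j-1}\alpha_l\alpha_{j-l}.
\]
In particular, every $\alpha_j$ is positive.

Let $\Theta=\sum_j\nu_jz^j/(j\tau)$, so that $\dot\Theta=i\nu$. Define
\[
\mathsf a=\sum_ja_jz^j=e^{\Theta}(u+iv),\qquad \mathsf b=\sum_jb_jz^j=e^{-\Theta}(u-iv).
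\]
The equations $E_1\pm iE_2=0$ become
\[
-\mathsf a''+\big(1-(\omega+\tau z\partial_z)^2\big)\mathsf a=\mathsf a^2\mathsf b,\qquad
-\mathsf b''+\big(1-(\omega-\tau z\partial_z)^2\big)\mathsf b=\mathsf b^2\mathsf a .
\]
This means that $\cL(\tau)(a_1,b_1)=0$ and $\cL(j\tau)(a_j,b_j)=G_j$ for $2\le j\le n$, with $G_j$ formed as in \eqref{eq:harm}. Since $u_j,v_j=O(\tau^2)$,
\begin{equation}\label{eq:asym}
(a_j,b_j)=\frac{\tau\alpha_j}j\,(Q,-Q)+o(\tau)\quad\text{in }H^2_{1/3},\qquad1\le j\le n .
\end{equation}
In particular $(a_1,b_1)\ne0$. By Proposition~\ref{prop:spec}, $\tau=\lambda$ and $(a_1,b_1)$ is a multiple of $Y$. Thus $\lambda\to0$, and $n\lambda<1-\omega$ near $\omega_*$. Up to the normalization of $Y$, the pairs $(a_j,b_j)$ are the harmonics \eqref{eq:harm}, and $(a_n,b_n)$ is the unique $L^2$ solution of $\cL(n\lambda)W=G_n$.

\smallskip\noindent\emph{Step 4: The tail of the last harmonic.}
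Suppose that $\omega\in\Sigma_n$. Then $a_n\in H^2_\beta$ for some $\beta>\kappa_n$, and
\[
(-\px^2+\kappa_n^2)a_n=Q^2(2a_n+b_n)+G_n^+ .
\]
So the right side annihilates $\cosh(\kappa_nx)$. Each of the triple products in $G_n^+$ contains at least two factors of positive index. By \eqref{eq:asym}, $|G_n^+|\lesssim\tau^2e^{-|x|}$. Since $\kappa_n\to1/\sqrt2$, we obtain
\[
0=\int\big(Q^2(2a_n+b_n)+G_n^+\big)\cosh(\kappa_nx)=\frac{\tau\alpha_n}n\int Q^3\cosh(\kappa x)+o(\tau).
\]
This is impossible for $\omega$ close to $\omega_*$.
\end{proof}

\subsection{Bifurcation from the continuous spectrum}
At the right end of $I_n$, the harmonic $W_{n-1}$ ceases to decay. We follow it up to that point by separating its tail, as is usual for edge bifurcations \cite{CG}. Let $\mathbf e=(1,0)$, and note that
\begin{equation}\label{eq:tail}
(-\px^2+k^2)\sech^k=k(k+1)\sech^{k+2}.
\end{equation}

\begin{lemma}\label{lem:right}
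We have $r\to1$ as $\omega\uparrow1$. Near the right end of $I_n$ there is a parameter $k>0$, tending to $0$ at that end, in which $\Sigma_n$ is the set of positive zeros of a function analytic at $k=0$.
\end{lemma}

\begin{proof}
\emph{The case $n=2$.} Here $I_2=(\omega_*,1)$, and we use the rescaled operator \eqref{eq:M}. The relation $k^2=(1-r)(1+r\epsilon)$ defines an analytic function $r(k,\epsilon)$ near $(0,0)$, even in $k$, with $r(0,\epsilon)=1$. Consider the equation
\[
\cM_{r(k,\epsilon),\epsilon}\big(\sech^k\mathbf e+\tilde W\big)=0,\qquad\tilde W\in H^2_{1/2}.
\]
By \eqref{eq:tail}, its left side is an analytic function of $(k,\epsilon,\tilde W)$ with values in $H^0_{1/2}$. It vanishes at $k=\epsilon=0$ and $\tilde W=Y_0-\mathbf e$, since $\cM_{1,0}=\cN_1$. By Lemma~\ref{lem:count}, the operator $\cN_1\colon H^2_{1/2}\to H^0_{1/2}$ is injective. It has index $-1$, so its range is the annihilator of $Y_0$. The derivatives of the left side in $k$ and in $\epsilon$, paired with $Y_0$, are respectively
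\[
\int Y_0\cdot\cN_1\big((\log\sech)\,\mathbf e\big)=2,\qquad -2\int s^2=-\frac83 .
\]
The implicit function theorem gives a solution $(k,\tilde W)$ that is analytic in $\epsilon$, with $k=\frac43\epsilon+O(\epsilon^2)$. For small $\epsilon>0$ we have $k>0$, so $\sech^k\mathbf e+\tilde W$ belongs to $L^2$. By Proposition~\ref{prop:spec} it is the internal mode. Hence $r\to1$, and we may use $k$ as the parameter.

This eigenfunction is analytic at $k=0$ with values in $H^2_{-1/8}$. The source $G_2$ is $\sech$ times a quadratic expression in it, so $G_2$ is analytic with values in $H^0_{1/2}$. The operator of the second harmonic is $\cM_{2r,\epsilon}$. At $k=0$ it has $k_1^2=-1$ and $k_2^2=3$. So it has index $-1$ on $H^2_{1/2}$, and it is injective by Lemma~\ref{lem:emb}. Thus \eqref{eq:border} defines a function $\Gamma$ that is analytic at $k=0$. By Lemma~\ref{lem:analytic}(2), its positive zeros correspond to $\Sigma_2$.

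\smallskip\noindent\emph{The case $n\ge3$.} By the first case and Lemma~\ref{lem:left}, $r$ maps onto $(0,1)$, and $I_n=(\omega_*,\omega_{n-1})$. Since $r'>0$, the relation $k^2=1-(\omega+(n-1)\lambda)^2$ defines $\omega$ as an analytic function of $k$ near $0$, with $\omega=\omega_{n-1}$ at $k=0$. For small $\beta>0$, the functions $W_0,\dots,W_{n-2}$ and $G_{n-1}$ are analytic near $\omega_{n-1}$ with values in $H^2_{2\beta}$, because $\omega_{n-1}\in I_{n-1}$. By \eqref{eq:tail}, the map
\[
\R\times H^2_\beta\ni(\alpha,\tilde W)\longmapsto\cL((n-1)\lambda)\big(\alpha\sech^k\mathbf e+\tilde W\big)\in H^0_\beta
\]
is analytic in $k$ and Fredholm of index $0$. It is injective at $k=0$, because there is no threshold resonance. Inverting it, we see that $W_{n-1}$ extends analytically to $k=0$ with values in $H^2_{-\beta}$.

Each product in $G_n$ contains at most one factor of index $n-1$. So $G_n$ is analytic at $k=0$ with values in $H^0_\beta$. The operator $\cL(n\lambda)$ is injective and has index $-1$ on $H^2_\beta$. We conclude with \eqref{eq:border} as before.
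\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:FGR}]
By Lemmas \ref{lem:left} and \ref{lem:right}, $r$ maps $(\omega_*,1)$ onto $(0,1)$, and $I_n=(\omega_*,\omega_{n-1})$. By Lemma~\ref{lem:analytic}(3) and connectedness, $\Sigma_n$ either equals $I_n$ or has no accumulation point in $I_n$. Lemma~\ref{lem:left} excludes the first possibility, and it also excludes accumulation at $\omega_*$. The analytic function of Lemma~\ref{lem:right} therefore does not vanish identically, so $\Sigma_n$ does not accumulate at $\omega_{n-1}$ either. Hence $\Sigma_n$ is finite. By Lemma~\ref{lem:analytic}(1), condition \eqref{eq:FGR} holds on $(\omega_n,\omega_{n-1})\setminus\Sigma_n$.
\end{proof}

\end{document}
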